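\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\ve}{\varepsilon}
\newcommand{\bve}{\bar\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\dr}{\frac{dr}{r}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\capp}{Cap}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{mlemma}{Main Lemma}[section]
\numberwithin{equation}{section}

\begin{document}

\title{A short proof of Carleson's $\ve^2$ conjecture in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
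\subjclass[2020]{28A75, 28A78, 28A12}
\keywords{Tangent points, Carleson square function, rectifiability}

\begin{abstract}
Let $\Omega^+,\Omega^-\subset\R^{n+1}$ be disjoint Borel sets, and let $\ve_n(x,r)$ measure how far their traces on $\partial B(x,r)$ are from complementary hemispheres. Fleschler, Tolsa and Villa proved that the set where $\int_0^1\ve_n(x,r)^2\,dr/r<\infty$ is $n$-rectifiable. We give a short and elementary proof. We mollify $\one_{\Omega^+}-\one_{\Omega^-}$ and follow the zero set of the result as the scale increases. This motion distorts distances only to second order in $\ve_n$, and it can break down only at scales where the set has a large gap. We also shorten the passage from rectifiability to true tangents under the capacity density condition for $n\ge2$, recover the planar theorem of Jaye, Tolsa and Villa, and show that the capacity density condition alone does not suffice in the plane.
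\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to give a short proof of the higher dimensional version of Carleson's $\ve^2$ conjecture, which is due to Fleschler, Tolsa and Villa \cite{FTV}. We begin in the plane. Given disjoint open sets $\Omega^\pm\subset\R^2$, let $I^\pm(x,r)$ be a longest open arc of $\Omega^\pm\cap\partial B(x,r)$, and put
$$\ve(x,r)=\frac1r\max_{i=+,-}\big|\pi r-\HH^1(I^i(x,r))\big|,\qquad \EE(x)^2=\int_0^1\ve(x,r)^2\,\dr .$$
Carleson conjectured the following. Bishop \cite{Bi} showed that $\EE$ is finite at almost every tangent point, and Jaye, Tolsa and Villa \cite{JTV} proved the converse.

\begin{theorem}\label{jtv}
Let $\Omega^\pm$ be the two complementary components of a Jordan curve. Then $\HH^1$-almost every point $x$ of the curve satisfies: $\EE(x)<\infty$ if and only if $x$ is a tangent point.
\end{theorem}

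Tangents are understood as follows, in any dimension. For a unit vector $u$ and $a\in(0,1)$, let $X_a(x,u)=\{y:|(y-x)\cdot u|>a|y-x|\}$. A point $x\in\partial\Omega^+\cap\partial\Omega^-$ is a \emph{tangent point} for the disjoint open sets $\Omega^\pm\subset\R^{n+1}$ if there is $u$ with this property: for each $a$ and all small $r$, one half of $X_a(x,u)\cap B(x,r)$ lies in $\Omega^+$ and the other half lies in $\Omega^-$.

\subsection{The coefficient $\ve_n$ and the rectifiability result}
Let $\Omega^\pm\subset\R^{n+1}$ be disjoint Borel sets. Write $S(x,r)=\partial B(x,r)$, and $S_e^\pm(x,r)=\{y\in S(x,r):\pm(y-x)\cdot e>0\}$ for a unit vector $e$. Following \cite{FTV}, define
\begin{equation}\label{defeps}
\ve_n(x,r)=\frac1{r^n}\min_{|e|=1}\HH^n\big((S_e^+(x,r)\setminus\Omega^+)\cup(S_e^-(x,r)\setminus\Omega^-)\big)
\end{equation}
and $\EE_n(x)^2=\int_0^1\ve_n(x,r)^2\,dr/r$. A set is \emph{$n$-rectifiable} if countably many Lipschitz images of $\R^n$ cover $\HH^n$-almost all of it. The main result is \cite[Theorem A]{FTV}.

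\begin{theorema}\label{thmA}
Let $n\ge1$ and let $\Omega^+,\Omega^-\subset\R^{n+1}$ be disjoint Borel sets. Then the set $\{x\in\R^{n+1}:\EE_n(x)<\infty\}$, and hence each of its subsets, is $n$-rectifiable.
\end{theorema}

Our proof uses only calculus, the existence theorem for ordinary differential equations and the $5r$-covering lemma. It also bounds the Hausdorff measure of the set where the square function is small; see \eqref{measure}. We do not pursue the Lipschitz graph variant \cite[Theorem A*]{FTV}. We do recover the following consequence, also from \cite{FTV}.

\begin{coro}\label{coroL1}
For $\HH^n$-almost every $x$ with $\EE_n(x)<\infty$, the characteristic functions of $(\Omega^\pm-x)/r$ converge in $L^1_{loc}$, as $r\to0$, to those of two complementary half-spaces.
\end{coro}

\subsection{Characteristic constants and true tangents}
Suppose now that $\Omega^\pm$ are open, and let $F=\R^{n+1}\setminus(\Omega^+\cup\Omega^-)$. If $V\subset\bS^n$ is open with first Dirichlet eigenvalue $\lambda(V)$, its \emph{characteristic constant} is the root $\alpha\ge0$ of $\alpha(\alpha+n-1)=\lambda(V)$, with $\alpha=\infty$ if $V=\varnothing$. Let $\alpha^\pm(x,r)$ be the characteristic constant of $\bS^n\cap(\Omega^\pm-x)/r$, and put
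$$\A(x)^2=\int_0^1\min\big(1,\alpha^+(x,r)+\alpha^-(x,r)-2\big)\,\dr .$$

\begin{theorema}\label{thmB}
Let $\Omega^+,\Omega^-\subset\R^{n+1}$ be disjoint open sets. Assume that either
\begin{itemize}
\item[(i)] $n\ge2$ and $\Omega^+\cup\Omega^-$ satisfies the capacity density condition \textup{(}CDC\textup{)}, or
\item[(ii)] $n=1$ and the diameters of the components of $F$ are bounded away from zero.
\end{itemize}
Then, outside an $\HH^n$-null set, $\A(x)<\infty$ if and only if $x$ is a tangent point. In case \textup{(ii)} the same holds with $\EE$ in place of $\A$.
\end{theorema}

Case (i) is \cite[Theorem B]{FTV} for $n\ge2$, and case (ii) contains Theorem \ref{jtv}. In \cite{FTV} the result is stated under the CDC for $n=1$ too. That statement is false, as we show in Appendix \ref{app}. As in \cite{FTV}, the ``if'' part of Theorem \ref{thmB} is quoted from \cite{FTV2}, and what we prove is the ``only if'' part. The three results on eigenvalues and capacities that we quote are listed in Section \ref{secquoted}. They are also taken as known in \cite{FTV}, and they play no role in Theorem \ref{thmA}.

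\subsection{Related literature}
As far as we know, the only proof of Theorem \ref{thmA} so far is the original one, which develops the method of \cite{JTV}; see the survey \cite{T}. It constructs approximate corkscrew balls, obtains flatness by a compactness argument with real analytic varieties, builds a Lipschitz graph by a stopping time argument, and controls the graph by Fourier analysis. A further argument gives $\sigma$-finiteness. We need none of these steps. The recent works \cite{CET,TW} concern the related question of $C^{1,\alpha}$ regularity under power decay of the coefficients.

Several of our ideas have precedents. Smoothed coefficients appear in \cite{JTV}. The approximate central symmetry of $\Omega^\pm$, a relative of the local symmetry condition of David and Semmes \cite{DS}, is used in \cite{FTV}, as is the comparison of spheres with two different centres. Hong and Wang \cite{HW} used level sets of a mollified characteristic function to prove Reifenberg's theorem. That motion in the normal direction distorts length only quadratically is the principle behind the parametrizations of Toro \cite{To} and David and Toro \cite{DT}. Iterating a covering whose content decreases is familiar from Naber and Valtorta \cite{NV}. For true tangents we follow the plan of \cite{FTV}: Lemma \ref{slicing} is a version of their spherical form of Mattila's slicing theorem (see \cite[Chapter 10]{M}), with a shorter proof. What we believe to be new is Main Lemma \ref{ml1}, together with the observation that central symmetry at a single point controls both the speed and the curvature of the level set near that point.

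\subsection{Structure of the article}
In Section \ref{secaux} we introduce a mollification $U(\cdot,r)$ of $\one_{\Omega^+}-\one_{\Omega^-}$ at scale $r$. Section \ref{secmain} deduces the theorems from three Main Lemmas, which correspond to the following steps. Let $E$ be a set on which the square function is small.
\begin{itemize}
\item[\emph{Step 1.}] If $\nabla U(x,r)$ is small at some $x\in E$, then $E\cap B(x,r/2)$ has diameter much smaller than $r$ (Section \ref{secgap}).
\item[\emph{Step 2.}] While $\nabla U$ is not small, the normal flow of $\{U(\cdot,r)=0\}$ carries $E$ in a bi-Lipschitz way into a smooth hypersurface (Section \ref{secflow}). This completes the proof of Theorem \ref{thmA}.
\item[\emph{Step 3.}] Blow-ups at density points of $E$ are half-spaces (Section \ref{secL1}), and slicing turns this into true tangents (Section \ref{sectrue}).
\end{itemize}

\section{Preliminaries}

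\subsection{Notation}
Constants $c,C$, and those implicit in $\lesssim$, depend only on $n$ unless we say otherwise. Balls $B(x,r)$ are open, and $|T|$ is the Lebesgue measure of $T\subset\R$. Throughout,
$$f=\one_{\Omega^+}-\one_{\Omega^-}.$$
The quantity minimized in \eqref{defeps} is continuous in $e$ and, by Fubini's theorem, Borel in $(x,r)$. So $\ve_n$ is Borel, and we may fix a minimizer $e(x,r)$ which is Borel in $r$. When $\Omega^\pm$ are open, $\alpha^\pm$ and $\HH^1(I^\pm)$ are semicontinuous in $(x,r)$, and hence Borel.

\subsection{Capacities, the CDC, and the quoted results}\label{secquoted}
This subsection is needed only for Theorem \ref{thmB}. For $s>0$ and $K$ compact, put
$$I_s(\nu)=\iint\frac{d\nu(z)\,d\nu(w)}{|z-w|^s},\qquad \capp_s(K)=\sup_\nu\frac{\nu(K)^2}{I_s(\nu)},$$
where $\nu$ runs over the nonzero finite measures on $K$. Recall that $\capp_s$ is continuous along decreasing sequences of compact sets. An open set $\Omega$ satisfies the CDC if $\capp_{n-1}(\bar B(z,r)\setminus\Omega)\ge c\,r^{n-1}$ for some $c>0$, all $z\in\partial\Omega$ and all $0<r<\diam\Omega$. For $n=1$ one asks instead that the logarithmic capacity be at least $c\,r$. We quote the following facts.
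\begin{itemize}
\item[(Q1)] For disjoint open sets, $\ve_n(x,r)^2\lesssim\min(1,\alpha^+(x,r)+\alpha^-(x,r)-2)$ if $n\ge2$ \cite[Theorem C]{FTV2}. If $n=1$ one has the elementary bounds $\ve_1^2\lesssim\ve^2\lesssim\min(1,\alpha^++\alpha^--2)$; see \cite[Section 1.3]{FTV2}.
\item[(Q2)] If $\Omega^\pm$ are disjoint Wiener regular domains, then $\A(x)<\infty$ at $\HH^n$-almost every tangent point \cite[Theorem D]{FTV2}.
\item[(Q3)] If $\Omega$ satisfies the CDC, there are $s>n-1$ and $c>0$, depending on $\Omega$, such that $\capp_s(\bar B(z,r)\setminus\Omega)\ge c\,r^s$ for all $z\in\partial\Omega$ and all small $r$ (Lewis \cite{L}).
\end{itemize}

\section{Auxiliary coefficients}\label{secaux}

\subsection{The averaged coefficients}
Put
$$\bve(x,r)=\frac1r\int_0^{4r}\ve_n(x,s)\,ds,\qquad f_x(z)=\sgn\big(z\cdot e(x,|z|)\big).$$
By \eqref{defeps}, the integral of $|f(x+z)-f_x(z)|$ over $S(0,s)$ is at most $2s^n\ve_n(x,s)$. Integrating in $s$, and then using that $f_x$ is odd, we get
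\begin{align}
\int_{B(0,4r)}|f(x+z)-f_x(z)|\,dz&\lesssim r^{n+1}\,\bve(x,r),\label{model}\\
\int_{B(0,4r)}|f(x+z)+f(x-z)|\,dz&\lesssim r^{n+1}\,\bve(x,r).\label{odd}
\end{align}
For $\delta,R>0$, let
$$E(\delta,R)=\Big\{x:\int_0^{4R}\ve_n(x,s)^2\,\frac{ds}s\le\delta^2\Big\}.$$
Cauchy--Schwarz gives $\bve(x,r)^2\le\frac4r\int_0^{4r}\ve_n(x,s)^2ds$. From this and Fubini,
\begin{equation}\label{hardy}
\sup_{0<r\le R}\bve(x,r)\le4\delta\quad\text{and}\quad\int_0^R\bve(x,r)^2\,\dr\le16\delta^2\qquad\text{for }x\in E(\delta,R).
\end{equation}

\subsection{The smoothed function}
Let $T=[1,1+\frac1{100}]$. Fix a smooth non-increasing function $\varphi$ on $\R$ which equals $1$ to the left of $T$ and $0$ to the right of $T$. Define
$$U(z,r)=\frac1{r^n}\int f(y)\,\varphi\Big(\frac{|y-z|^2}{r^2}\Big)\,dy .$$
This function is smooth on $\R^{n+1}\times(0,\infty)$ and scales like a length. The symbol $\nabla$ refers to the variable $z$.

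\begin{lemma}\label{lemU}
For all $x,z\in\R^{n+1}$ and $r>0$,
\begin{gather}
|U(x,r)|\lesssim r\,\bve(x,r),\qquad|\nabla^2U(z,r)|\lesssim1/r,\label{U1}\\
|\partial_rU(z,r)|+r\,|\nabla^2U(z,r)|\lesssim\bve(x,r)+|z-x|/r.\label{U2}
\end{gather}
\end{lemma}

\begin{proof}
Each of $U/r$, $\partial_rU$ and $r\nabla^2U$ is the convolution of $f$ with an \emph{even} kernel supported in $B(0,2r)$. These kernels are $O(r^{-n-1})$ and their gradients are $O(r^{-n-2})$. So the three functions are $O(1)$ and $(C/r)$-Lipschitz in $z$. By \eqref{odd}, they are $O(\bve(x,r))$ at $z=x$.
\end{proof}

\section{The Main Lemmas and the proofs of Theorems \ref{thmA} and \ref{thmB}}\label{secmain}

\subsection{The first two main lemmas and rectifiability}
The first lemma says that a small gradient forces a gap.

\begin{mlemma}\label{ml1}
There is $c_0=c_0(n)>0$ such that, if $|\nabla U(x,r)|\le c_0$ and $|x-y|\le r/2$, then
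$$|x-y|\lesssim r\,\big(\bve(x,r)+\bve(y,r)\big).$$
\end{mlemma}

The second one gives a bi-Lipschitz map above the scales at which the gradient is small.

\begin{mlemma}\label{ml2}
There are $\Lambda\ge10$ and $\delta_0>0$, depending only on $n$, with the following property. Let $A$ be a set of diameter $D\in(0,\infty)$, let $R=\Lambda D$, and suppose that $A\subset E(\delta,R)$ with $\delta\le\delta_0$. Let $h:A\to[0,2D]$ be such that $|\nabla U(x,r)|\ge c_0$ whenever $x\in A$ and $h(x)<r\le R$. Then there is a map $\Phi:A\to\R^n$ such that
\begin{equation}\label{bilip}
\tfrac12|x-y|\le|\Phi(x)-\Phi(y)|\le2|x-y|\qquad\text{if }\ \max(h(x),h(y))\le10|x-y|.
\end{equation}
\end{mlemma}

\begin{proof}[Proof of Theorem \ref{thmA} using Main Lemmas \ref{ml1} and \ref{ml2}]
Fix a small $\delta=\delta(n)\le\delta_0$. Call a bounded set $A$ \emph{admissible} if $A\subset E(\delta,\Lambda\diam A)$. Subsets of admissible sets are admissible. The set $\{\EE_n<\infty\}$ is covered by the sets $E(\delta,1/m)$, $m\ge1$, and hence by countably many admissible sets. So it suffices to prove that an admissible set $A$ of diameter $D>0$ is rectifiable.

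Put $R=\Lambda D$. For $x\in A$, let $h(x)$ be the largest $r\in(0,R]$ with $|\nabla U(x,r)|\le c_0$, and let $h(x)=0$ if there is none. By Main Lemma \ref{ml1} and \eqref{hardy},
\begin{equation}\label{gap}
\diam\big(A\cap B(x,h(x)/2)\big)\le C_1\delta\,h(x).
\end{equation}
In particular $h(x)\le2D$, for otherwise $D\le C_1\delta\Lambda D$, which is false for small $\delta$. Thus Main Lemma \ref{ml2} provides a map $\Phi$. It is bi-Lipschitz on $Z=\{x\in A:h(x)=0\}$, so $Z$ is rectifiable and $\HH^n(Z)\lesssim D^n$.

By the $5r$-covering lemma, there are countably many points $x_i\in A$ with $h_i=h(x_i)>0$ such that the balls $B(x_i,h_i/10)$ are disjoint and the sets $A_i=A\cap B(x_i,h_i/2)$ cover $A\setminus Z$. For $i\ne j$ we have $|x_i-x_j|\ge(h_i+h_j)/10$, so \eqref{bilip} applies. It shows that the balls $B(\Phi(x_i),h_i/20)\subset\R^n$ are disjoint and lie in a ball of radius $3D$. Hence $\sum_ih_i^n\le(60D)^n$, and by \eqref{gap},
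$$\sum_i(\diam A_i)^n\le(60C_1\delta D)^n\le\tfrac12D^n$$
if $\delta$ is small enough.

Each $A_i$ is admissible, so we can repeat the argument on those which are not single points, and continue in this way. After $k$ steps, $A$ is covered by a rectifiable set of measure at most $C\sum_{j<k}2^{-j}D^n$, together with sets whose diameters have $n$-th powers adding up to at most $2^{-k}D^n$. The points which never fall into the rectifiable part therefore form an $\HH^n$-null set. So $A$ is rectifiable, and moreover
\begin{equation}\label{measure}
\HH^n(A)\lesssim(\diam A)^n.\qedhere
\end{equation}
\end{proof}

\subsection{The third main lemma and true tangents}
In the setting of Theorem \ref{thmB}, put $\gamma=\min(1,\alpha^++\alpha^--2)$ if $n\ge2$, and $\gamma=\ve^2$ if $n=1$.

\begin{mlemma}\label{ml3}
Assume \textup{(i)} or \textup{(ii)} of Theorem \ref{thmB}. Let $G$ be a compact subset of a $C^1$ hypersurface $M$, and suppose that $\int_0^r\gamma(y,t)\,dt/t\to0$ as $r\to0$, uniformly for $y\in G$. Then every density point of $G$ with respect to $\HH^n|_M$ is a tangent point for $\Omega^+,\Omega^-$.
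\end{mlemma}

\begin{proof}[Proof of Theorem \ref{thmB}]
The Borel set $E=\{x:\int_0^1\gamma(x,r)\,dr/r<\infty\}$ is rectifiable by (Q1) and Theorem \ref{thmA}. So countably many $C^1$ hypersurfaces cover almost all of it. By Egorov's theorem, countably many sets $G$ as in Main Lemma \ref{ml3} do so too. Hence almost every point of $E$ is a tangent point. By (Q1), $E$ contains $\{\A<\infty\}$.

Conversely, under (i) or (ii) every component of $\Omega^\pm$ is Wiener regular. A tangent point for $\Omega^\pm$ is a tangent point for one of the countably many pairs of components, and passing to components can only increase $\alpha^\pm$. So (Q2) gives $\A(x)<\infty$, and hence $x\in E$, at almost every tangent point.
\end{proof}

\section{Two centres: proof of the first main lemma}\label{secgap}

At a single centre $x$, the direction $e(x,s)$ may oscillate wildly with $s$. We show that a second centre prevents this.

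\begin{lemma}\label{two}
Let $0<|x-y|\le r/2$, and put $\eta=\frac r{|x-y|}\big(\bve(x,r)+\bve(y,r)\big)$. Then there is a unit vector $\xi$ such that
$$\big|\{t\in T:e(x,r\sqrt t)\cdot\xi<\tfrac1{40}\}\big|\lesssim\sqrt\eta .$$
\end{lemma}

\begin{proof}
We may assume that $x=0$, $r=1$ and $\eta\le1$.

\emph{Step 1: two symmetries give a period.} Write
$$f(z+2y)-f(z)=\big[f(y+(z+y))+f(y-(z+y))\big]-\big[f(z)+f(-z)\big].$$
By \eqref{odd}, this has norm $\lesssim\bve(0,1)+\bve(y,1)$ in $L^1(B(0,3))$. Let $k=\lfloor1/|2y|\rfloor$ and $v=2ky$, so that $\lambda=|v|\in[\frac12,1]$. Adding $k$ translates of the last estimate and using \eqref{model}, we obtain
\begin{equation}\label{period}
\int_{B(0,2)}|f_0(z+v)-f_0(z)|\,dz\lesssim\eta .
\end{equation}

Rotate so that $v=(\lambda,0,\dots,0)$, and write $z=(z_1,\rho\omega)$ with $\rho>0$ and $\omega\in\bS^{n-1}$ (so $\omega=\pm1$ if $n=1$). We use $t=|z|^2$, $t'=|z+v|^2$ and $\omega$ as coordinates. Then
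$$z_1=\frac{t'-t-\lambda^2}{2\lambda},\qquad\rho=\sqrt{t-z_1^2},\qquad dz=\frac{\rho^{n-2}}{4\lambda}\,dt\,dt'\,d\HH^{n-1}(\omega).$$
We only consider $t\in T$ and $t'\in T\cup T'$, where $T'=T+\lambda^2$. In this range $\frac12\le\rho\le2$, and
\begin{equation}\label{z1}
|z_1+\lambda/2|\le\tfrac1{100}\ \text{ if }t'\in T,\qquad|z_1|\le\tfrac1{100}\ \text{ if }t'\in T'.
\end{equation}
Write $e(0,\sqrt t)=(b_1(t),b(t))\in\R\times\R^n$, so that
$$f_0(z)=\sgn\big(z_1b_1(t)+\rho\,\omega\cdot b(t)\big),\qquad f_0(z+v)=\sgn\big((z_1+\lambda)b_1(t')+\rho\,\omega\cdot b(t')\big).$$
Let $\Delta(t,t')=\fint_{\bS^{n-1}}|f_0(z+v)-f_0(z)|\,d\omega$. Then \eqref{period} gives
\begin{equation}\label{Delta}
\int_T\int_{T\cup T'}\Delta(t,t')\,dt'\,dt\lesssim\eta .
\end{equation}

\emph{Step 2: the direction is rarely close to the axis.} Let
$$T^\pm=\{t\in T:|b(t)|<\tfrac1{20},\ \pm b_1(t)>0\}.$$
Suppose that $t,t'\in T^+$. Then $b_1(t),b_1(t')>\frac9{10}$, while $z_1<-\frac15$ and $z_1+\lambda>\frac15$ by \eqref{z1}. The terms containing $\omega$ have modulus less than $\frac1{10}$. So $f_0(z)=-1$ and $f_0(z+v)=1$ for every $\omega$, that is, $\Delta(t,t')=2$. By \eqref{Delta}, $|T^+|^2\lesssim\eta$. In the same way, $|T^-|^2\lesssim\eta$.

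\emph{Step 3: the transverse part of the direction is nearly constant.} For $\sigma\in\R$ and $w\in\R^n$, consider the vector
$$m(\sigma,w)=\fint_{\bS^{n-1}}\sgn(\sigma+\omega\cdot w)\,\omega\,d\omega .$$
By symmetry it is a multiple of $w$. Pairing $\omega$ with $-\omega$ shows that the multiple is non-negative, and that
$$|m(\sigma,w)|\ge\fint_{\bS^{n-1}}|\omega_1|\,\one_{\{|\omega_1|>1/2\}}\,d\omega\gtrsim1\qquad\text{if }w\ne0\text{ and }|\sigma|\le|w|/2.$$
Let $\hat b=b/|b|$, with $\hat b$ a fixed unit vector where $b=0$. Take $t\in T_0=T\setminus(T^+\cup T^-)$ and $t'\in T'$. Then $|z_1b_1(t)|\le\frac1{100}$ and $\rho|b(t)|\ge\frac1{40}$. Hence
$$\fint f_0(z)\,\omega\,d\omega=\mu\,\hat b(t)\ \text{ with }\mu\gtrsim1,\qquad\fint f_0(z+v)\,\omega\,d\omega=\mu'\,\hat b(t')\ \text{ with }\mu'\ge0.$$
If $\hat b(t)\cdot\hat b(t')<\frac12$, it follows that $\Delta(t,t')\ge|\mu\hat b(t)-\mu'\hat b(t')|\ge\mu/2\gtrsim1$. By \eqref{Delta} and Fubini, there is $t'\in T'$ for which this happens only on a set of $t\in T_0$ of measure $\lesssim\eta$. Put $\xi=(0,\hat b(t'))$. For all other $t\in T_0$ we have $e(0,\sqrt t)\cdot\xi\ge|b(t)|/2\ge\frac1{40}$. Together with Step 2, this proves the lemma.
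\end{proof}

\begin{proof}[Proof of Main Lemma \ref{ml1}]
Assume that $x=0$, $r=1$ and $y\ne0$, and take $\eta,\xi$ from Lemma \ref{two}. By \eqref{model} and polar coordinates,
$$\nabla U(0,1)=2\int f(z)\,|\varphi'(|z|^2)|\,z\,dz=\int_TW(t)\,e(0,\sqrt t)\,dt+O(\eta),$$
where $W(t)=Ct^{n/2}|\varphi'(t)|$ and $C>0$. Let $c_0=\frac1{80}\int_TW$. Lemma \ref{two} gives
$$\xi\cdot\nabla U(0,1)\ge2c_0-C(\sqrt\eta+\eta).$$
So $|\nabla U(0,1)|\le c_0$ implies $\eta\gtrsim1$, which is the desired estimate.
\end{proof}

\section{The flow: proof of the second main lemma}\label{secflow}

As $r$ varies, the zero set of $U(\cdot,r)$ moves along its normal according to
\begin{equation}\label{ode}
p'(r)=-\frac{\partial_rU\;\nabla U}{|\nabla U|^2}\,(p(r),r).
\end{equation}
Indeed, $U(p(r),r)$ is constant along solutions. We first attach to each point a solution which stays close to it.

\begin{lemma}\label{traj}
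Let $\delta$ be small, $x\in E(\delta,R)$ and $0\le h<R$. Suppose that $|\nabla U(x,r)|\ge c_0$ for $h<r\le R$. Then \eqref{ode} has a solution $p$ on $[h,R]\setminus\{0\}$ along which $U=0$ and $|\nabla U|\ge c_0/2$, and such that $\beta(r)=\bve(x,r)+|p(r)-x|/r$ satisfies
\begin{equation}\label{beta}
\sup\beta\lesssim\delta,\qquad\int_h^R\beta(r)^2\,\dr\lesssim\delta^2 .
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $h>0$. By \eqref{U1} there is a small $c_1=c_1(n)\in(0,1)$ such that $|\nabla U(z,r)-\nabla U(x,r)|\le c_0/2$ when $|z-x|\le c_1r$. Also $|U(x,h)|\lesssim\delta h$. Moving from $x$ along the line parallel to $\nabla U(x,h)$, we therefore find a zero $p(h)$ of $U(\cdot,h)$ with $|p(h)-x|\lesssim\delta h$. Solve \eqref{ode} from this point for as long as $\tau(r)=|p(r)-x|/r$ stays below $c_1$.

Write $\bve=\bve(x,r)$. By \eqref{U2}, $|\partial_rU(p,r)|\lesssim\bve+\tau$. Since $U(p,r)=0$, Taylor's formula at $p$ and \eqref{U1} give
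$$|\nabla U(p,r)\cdot(p-x)|\le|U(x,r)|+C|p-x|^2/r\lesssim r(\bve+\tau^2).$$
Hence, by \eqref{ode},
$$r(\tau^2)'+2\tau^2=\frac2r\,p'\cdot(p-x)\le C(\bve+\tau)(\bve+\tau^2)\le\tau^2+C'\bve^2,$$
provided that $c_1$ was chosen small enough. That is,
\begin{equation}\label{diffineq}
(r\tau^2)'=r(\tau^2)'+\tau^2\le C'\bve^2 .
\end{equation}
Since $\bve\le4\delta$ and $\tau(h)\lesssim\delta$, integration gives $\tau\lesssim\delta$. So $\tau$ never reaches $c_1$, and the solution exists up to $r=R$. Dividing \eqref{diffineq} by $r$, integrating, and using \eqref{hardy}, we get
$$\int_h^R\tau^2\,\dr\le\tau(h)^2+C'\int_h^R\bve^2\,\dr\lesssim\delta^2.$$

If $h=0$, apply the preceding case with $h=R/j$, $j\ge2$. The resulting curves have speed $\lesssim\delta$, so a subsequence converges locally uniformly on $(0,R]$. The limit solves \eqref{ode}, and it satisfies \eqref{beta} by Fatou's lemma.
\end{proof}

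\begin{proof}[Proof of Main Lemma \ref{ml2}]
For each $x\in A$, fix $p_x$ and $\beta_x$ as in Lemma \ref{traj}, with $h=h(x)$. Let $x,y\in A$ be distinct, put $\rho=|x-y|$, and suppose that $h(x),h(y)\le10\rho$. For $10\rho\le r\le R$, write $p=p_x(r)$, $q=p_y(r)$ and $\ell=|p-q|$.

Both $p$ and $q$ are zeros of $U(\cdot,r)$. So Taylor's formula and \eqref{U2} give
$$|\nabla U(p,r)\cdot(p-q)|\le\ell^2\sup_{[p,q]}|\nabla^2U(\cdot,r)|\lesssim\frac{\ell^2}r\Big(\beta_x+\frac\ell r\Big).$$
Also $|\partial_rU(p,r)|\lesssim\beta_x$, again by \eqref{U2}. The same estimates hold at $q$, with $\beta_y$. As $\ell\ell'=(p'-q')\cdot(p-q)$, equation \eqref{ode} yields, as long as $\ell>0$,
\begin{equation}\label{key}
|(\log\ell)'|\lesssim\frac{\beta_x^2+\beta_y^2}r+\frac{\delta\,\ell}{r^2}.
\end{equation}
By \eqref{beta}, $|\ell(10\rho)-\rho|\lesssim\delta\rho$. Over any interval starting at $10\rho$ on which $\rho/2\le\ell\le2\rho$, the right hand side of \eqref{key} has integral $\lesssim\delta$. So $|\log(\ell/\rho)|\lesssim\delta$ on such an interval, and by continuity this persists up to $r=R$. For small $\delta_0$ we conclude that
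\begin{equation}\label{top}
\tfrac23|x-y|\le|p_x(R)-p_y(R)|\le\tfrac32|x-y|.
\end{equation}

Finally, fix $x_0\in A$ and let $N=\nabla U(x_0,R)$, so that $|N|\ge c_0$. If $\delta_0$ is small in terms of $\Lambda$, all the points $p_x(R)$ lie in $B(x_0,2D)$. By \eqref{U1}, on this ball we have $|\nabla U(\cdot,R)-N|\le C/\Lambda\le|N|/2$, once $\Lambda=\Lambda(n)$ is large. Any two zeros $p,q$ of $U(\cdot,R)$ in the ball thus satisfy $|N\cdot(p-q)|\le\frac12|N||p-q|$. Hence the orthogonal projection $\Pi$ onto $N^\perp\cong\R^n$ satisfies $|\Pi(p-q)|\ge\frac34|p-q|$. By \eqref{top}, the map $\Phi(x)=\Pi(p_x(R))$ satisfies \eqref{bilip}.
\end{proof}

The proof of Theorem \ref{thmA} is now complete.

\section{$L^1$ tangents}\label{secL1}

From now on we write $z=(z',z_{n+1})$ and $L=\{z_{n+1}=0\}$.

\begin{lemma}\label{blow}
Suppose that $0\in G$ and that, as $r\to0$, we have $\sup_{y\in G}\bve(y,r)\to0$ and $\dist(y,G/r)\to0$ for each $y\in L$. Then $f(rz)$ converges in $L^1_{loc}$ either to $\sgn z_{n+1}$ or to $-\sgn z_{n+1}$.
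\end{lemma}

\begin{proof}
Let $g$ be a weak-$*$ limit of $f(r_j\,\cdot)$, where $r_j\to0$. By \eqref{model}, it is also the weak-$*$ limit of $g_j=f_0(r_j\,\cdot)$. Each $y\in L$ is a limit of points $y_j\in G/r_j$, so \eqref{odd} gives $g(y+z)=-g(y-z)$ for almost every $z$. Composing two such reflections, we see that $g$ is an odd function of $z_{n+1}$ alone.

Fix $r>0$, and take $y\in L$ with $|y|=r/3$. Apply Lemma \ref{two} to the points $0$ and $r_jy_j$ at the scale $r_jr$. Then $\eta\to0$, and along a subsequence the resulting unit vectors converge to some $\xi$. It follows that $g_j\to1$ in measure on the open set
$$\big\{z:\ 1<|z|^2/r^2<1+\tfrac1{100},\ \ |z/|z|-\xi|<\tfrac1{50}\big\},$$
so $g=1$ there. Hence there is an open interval $J\subset(0,2r)$ such that $g=1$ on $\R^n\times J$, or $g=-1$ on $\R^n\times J$. By symmetry, consider the first case. Since $g_j\le1$, we have $g_j\to1$ in $L^1_{loc}(\R^n\times J)$, and almost everywhere along a further subsequence.

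For $z_{n+1}>2r$, $z'\neq0$ and $t\in J$, put $z^\pm=(\pm\sqrt{|z|^2-t^2}\,z'/|z'|,\,t)$. Then $|z^\pm|=|z|$, and $z$ is a linear combination of $z^+$ and $z^-$ with positive coefficients. On this sphere $g_j$ is the sign of a linear function, so $g_j(z^+)=g_j(z^-)=1$ implies $g_j(z)=1$. Preimages of null sets under $(z,t)\mapsto z^\pm$ are null. Therefore $g_j\to1$ almost everywhere on $\{z_{n+1}>2r\}$, and $g=1$ there.

As $r$ was arbitrary, $g=\pm\sgn z_{n+1}$. Since $|f|\le1=|g|$, the convergence holds in $L^1_{loc}$. The sign does not depend on the sequence, because $\int_{B(0,1)}f(rz)\sgn z_{n+1}\,dz$ is continuous in $r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coroL1}]
By Theorem \ref{thmA} and Egorov's theorem, almost all of $\{\EE_n<\infty\}$ is covered by countably many compact subsets $G$ of $C^1$ hypersurfaces on which $\bve(\cdot,r)\to0$ uniformly. After a rigid motion, Lemma \ref{blow} applies at every density point of $G$.
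\end{proof}

\section{Spherical slicing and true tangents}\label{sectrue}

Fix $a\in(0,1)$ and let $Q=\{z:|z|\le2,\ z_{n+1}\ge a/2\}$. In the next lemma, $\mu$ is the restriction of $\HH^n$ to a Borel subset of $\Gamma\cap B(0,1)$, where $\Gamma$ is the graph of a $C^1$ function $\chi$ on the unit ball of $\R^n$ with $|\chi|,|\nabla\chi|\le a/40$. Note that $a/4\le|y-z|\le3$ for $y\in\Gamma\cap B(0,1)$ and $z\in Q$.

\begin{lemma}\label{slicing}
For distinct $z,w\in Q$ and $\rho>0$,
\begin{equation}\label{transv}
\mu\big(\{y:\big||y-z|-|y-w|\big|\le\rho\}\big)\lesssim_a\rho/|z-w|.
\end{equation}
Moreover, for every compact $K\subset Q$ and $s>1$,
\begin{equation}\label{slice}
\|\mu\|^2\capp_s(K)\lesssim_a\int\!\!\int_{a/4}^3\capp_{s-1}(K\cap S(y,t))\,dt\,d\mu(y).
\end{equation}
\end{lemma}

\begin{proof}
Let $m=(z+w)/2$, $\theta=(z-w)/|z-w|$ and $b=3\rho/|z-w|$. We may assume that $b<a/20$. From $|y-w|^2-|y-z|^2=2(y-m)\cdot(z-w)$ we see that the points $y$ in \eqref{transv} satisfy $|(y-m)\cdot\theta|\le b$. If $|\theta'|\le a/20$ there are no such points, since $|(y-m)\cdot\theta|\ge\frac a4-3|\theta'|>b$. Otherwise the function $y'\mapsto((y',\chi(y'))-m)\cdot\theta$ has derivative at least $a/40$ in the direction of $\theta'$, and \eqref{transv} follows by Fubini.

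Let $\nu$ be a probability measure on $K$ with $I_s(\nu)<\infty$. For small $\rho>0$ put
$$K^\rho_{y,t}=\{z\in K:\big||z-y|-t\big|\le\rho\},\qquad\nu_{y,t}=\frac1{2\rho}\,\nu|_{K^\rho_{y,t}} .$$
Then $\int\nu_{y,t}(K)\,dt=1$, and $\nu_{y,t}(K)^2\le\capp_{s-1}(K^\rho_{y,t})\,I_{s-1}(\nu_{y,t})$. By Cauchy--Schwarz,
$$\|\mu\|^2\le\iint\capp_{s-1}(K^\rho_{y,t})\,dt\,d\mu(y)\cdot\iint I_{s-1}(\nu_{y,t})\,dt\,d\mu(y).$$
By Fubini and \eqref{transv}, the last factor is at most
$$\frac1{2\rho}\iint\frac{\mu\big(\{y:\big||y-z|-|y-w|\big|\le2\rho\}\big)}{|z-w|^{s-1}}\,d\nu(z)\,d\nu(w)\lesssim_aI_s(\nu).$$
As $\rho\downarrow0$, the compact sets $K^\rho_{y,t}$ decrease to $K\cap S(y,t)$. Dominated convergence and optimization in $\nu$ give \eqref{slice}.
\end{proof}

\begin{proof}[Proof of Main Lemma \ref{ml3}]
Let the density point be $0$, and let $L$ be the tangent plane of $M$ there. By (Q1) and Lemma \ref{blow}, we may assume that $f(rz)\to\sgn z_{n+1}$ in $L^1_{loc}$. In particular $0\in\partial\Omega^+\cap\partial\Omega^-$.

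Put $\Omega=\Omega^+\cup\Omega^-$ and $u=(0,\dots,0,1)$. Suppose that $X_a(0,u)\cap B(0,r)$ misses $\partial\Omega$. Then each of its halves lies in one of $\Omega^+$, $\Omega^-$, $F$, and the convergence of $f$ shows that the upper half lies in $\Omega^+$ and the lower half in $\Omega^-$. So if $0$ is not a tangent point, there are $a\in(0,1)$ and $z_j\in\partial\Omega\cap X_a(0,u)$ with $r_j=|z_j|\to0$. By symmetry we may take the $z_j$ above $L$. From here on, constants may depend on $a$ and $\Omega$.

\emph{Step 1: choice of a sphere.} Dilate by $1/r_j$, and mark the dilated objects with an index $j$. Let
$$K_j=F_j\cap\bar B(z_j/r_j,a/2)\subset Q,\qquad\mu_j=\HH^n|_{G_j\cap B(0,1)}.$$
For large $j$, Lemma \ref{slicing} applies to $\mu_j$, and $\|\mu_j\|\approx1$. We claim that there is a set of pairs $(y,t)$ with $t\in[a/4,3]$, of $(\mu_j\times dt)$-measure $\gtrsim1$, on which
\begin{equation}\label{fat}
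\capp_{s-1}(K_j\cap S(y,t))\gtrsim1\ \text{ if }n\ge2,\qquad K_j\cap S(y,t)\ne\varnothing\ \text{ if }n=1.
\end{equation}
Here $s>n-1$ is given by (Q3). If $n\ge2$, then $s>1$ and $\capp_s(K_j)\gtrsim1$. The claim follows from \eqref{slice}, whose integrand is bounded. If $n=1$ and $j$ is large, the component of $F_j$ through $z_j/r_j$ leaves $\bar B(z_j/r_j,a/2)$. So $K_j$ contains a continuum through two points $z,w$ with $|z-w|=a/2$. By \eqref{transv}, $\big||y-z|-|y-w|\big|\gtrsim1$ on a set carrying half of $\mu_j$, and $S(y,t)$ meets the continuum for every $t$ between these two distances. This proves the claim.

On the other hand, by the hypothesis on $\gamma$ and the convergence of $f$, the function
$$\gamma_j(y,t)+\int_{S(y,t)}|f(r_jz)-\sgn z_{n+1}|\,d\HH^n(z),\qquad t\in[a/4,3],$$
tends to $0$ in $L^1(\mu_j\times dt)$. So we can choose pairs $(y_j,t_j)$ which satisfy \eqref{fat} and along which this function tends to $0$. Note that $\dist(y_j,L)\to0$.

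Map $S(y_j,t_j)$ onto $\bS^n$ by $z\mapsto(z-y_j)/t_j$. Let $V_j^\pm$ and $K_j'$ be the images of the traces of $\Omega_j^\pm$ and $K_j$, and let $H^\pm$ be the open upper and lower hemispheres. Then
\begin{equation}\label{conv}
\one_{V_j^\pm}\to\one_{H^\pm}\ \text{ in }L^1(\bS^n),\qquad K_j'\subset\{\omega_{n+1}\ge a/12\}\setminus V_j^+ .
\end{equation}

\emph{Step 2: the case $n=1$.} Since $\gamma_j(y_j,t_j)\to0$, the length of the longest arc of $V_j^+$ tends to $\pi$. By \eqref{conv} this arc converges to $H^+$, so it eventually contains $K_j'\neq\varnothing$. This is a contradiction.

\emph{Step 3: the case $n\ge2$.} Now the characteristic constants $\alpha_j^\pm$ of $V_j^\pm$ satisfy $\alpha_j^++\alpha_j^-\to2$. Choose Lipschitz functions $\psi_j^\pm\ge0$, compactly supported in $V_j^\pm$, with $\|\psi_j^\pm\|_2=1$ and $\|\nabla\psi_j^\pm\|_2^2\le\lambda(V_j^\pm)+1/j$. Along a subsequence they converge, weakly in $W^{1,2}(\bS^n)$ and strongly in $L^2$, to functions $\psi^\pm$. By \eqref{conv}, $\psi^\pm$ vanishes almost everywhere outside $H^\pm$, so it belongs to $W_0^{1,2}(H^\pm)$.

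Since $\lambda(H^\pm)=n$, we get $\liminf\alpha_j^\pm\ge1$. Hence $\alpha_j^+\to1$, and so $\|\nabla\psi_j^+\|_2^2\to n=\|\nabla\psi^+\|_2^2$. Therefore $\psi^+$ is the first eigenfunction $c\max(\omega_{n+1},0)$ of $H^+$, and $u_j=\psi^+-\psi_j^+$ tends to $0$ strongly in $W^{1,2}$. By \eqref{conv}, $u_j\gtrsim1$ on $K_j'$.

By \eqref{fat}, there are probability measures $\nu_j$ on $K_j'$ with $I_{s-1}(\nu_j)\lesssim1$. We use two standard estimates. The first holds for Lipschitz functions, and the second holds because $s-1>n-2\ge0$:
$$|u_j(\omega)|\lesssim\int_{\bS^n}\frac{(|u_j|+|\nabla u_j|)(\zeta)}{|\omega-\zeta|^{n-1}}\,d\zeta,\qquad\int_{\bS^n}\frac{d\zeta}{|\omega-\zeta|^{n-1}|\tilde\omega-\zeta|^{n-1}}\lesssim_s\frac1{|\omega-\tilde\omega|^{s-1}} .$$
Together with Cauchy--Schwarz, they give
$$1\lesssim\int|u_j|\,d\nu_j\lesssim\|u_j\|_{W^{1,2}}\,I_{s-1}(\nu_j)^{1/2}\to0,$$
which is a contradiction.
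\end{proof}

\appendix
\section{The CDC does not suffice in the plane}\label{app}

The slicing inequality \eqref{slice}, like its counterpart in \cite{FTV}, needs $s>1$. When $n=1$, the CDC provides only some $s>0$, and the conclusion of Theorem \ref{thmB} can fail. Let $\mathcal C$ be the middle-thirds Cantor set, and put
$$K=\bigcup_{k\ge0}2^{-k}\big((\mathcal C+\mathbb Z)\times\{1\}\big),\qquad\Omega^+=\{z_2>0\}\setminus K,\qquad\Omega^-=\{z_2<0\}.$$
These two sets are open, and $F=L\cup K$. For $z\in F$ and $r>0$, the set $F\cap B(z,r)$ contains a similar copy of $\mathcal C$ of diameter $\gtrsim r$. Since $\mathcal C$ has positive logarithmic capacity, $\Omega^+\cup\Omega^-$ satisfies the CDC.

Let $x\in L$. As $\HH^1(K)=0$, almost every circle centred at $x$ misses $K$. So $\alpha^\pm(x,r)=1$ for almost every $r$, and $\A(x)=0$. However, $x$ is not a tangent point. Indeed, the only possible choice of $u$ is vertical, and for each $k\geq 0$ the cone $X_{1/2}(x,u)$ contains a point of $K$ at distance at most $2^{1-k}$ from $x$.

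\end{document}
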